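\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{An asymptotic proof of the skew Loebl--Koml\'os--S\'os conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a tree $T$ with at most $d$ edges, let $\phi(n,d,T)$ be the number of vertices of degree at least $d$ needed to force a copy of $T$ in an $n$-vertex graph. Li, Ma and Ning determined this function for paths, solving a problem of Erd\H{o}s, Faudree, Schelp and Simonovits. For general trees, Simonovits conjectured that $\phi(n,d,T)\le\lceil an/(d+1)\rceil$, where $a$ is the size of the smaller colour class of $T$. This strengthens the Loebl--Koml\'os--S\'os conjecture. We prove Simonovits's conjecture asymptotically: for every $\eps>0$ and all large $d$, we have $\phi(n,d,T)\le\lceil(1+\eps)an/d\rceil$ whenever $a\le(\frac12-\eps)d$. Earlier asymptotic results required a dense host graph or a tree of bounded degree. The approximate Loebl--Koml\'os--S\'os theorem of Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi is a special case, and so receives a much shorter proof.
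\end{abstract}

\section{Introduction}
How many vertices of large degree must a graph have before it contains a given tree? Erd\H{o}s, Faudree, Schelp and Simonovits \cite{EFSS} asked this for paths. In this paper we study the question for all trees.

\begin{dfn}
For a tree $T$ and integers $n>d\ge e(T)\ge1$, let $\phi(n,d,T)$ be the least integer $\phi$ such that $T$ is a subgraph of every $n$-vertex graph having $\phi$ or more vertices of degree at least $d$.
\end{dfn}

Li, Ma and Ning \cite{LMN} found the exact value for all paths. For the path with $k\neq4$ edges it is $\lfloor\frac{k-1}2\rfloor\lfloor\frac n{d+1}\rfloor+O(1)$. For arbitrary trees the central problem is the conjecture of Loebl, Koml\'os and S\'os \cite{EFLS} that $\phi(n,d,T)\le\lceil n/2\rceil$. Bazgan, Li and Wo\'zniak \cite{BLW} verified it for paths. Following work of Ajtai, Koml\'os and Szemer\'edi \cite{AKS}, Zhao \cite{Zhao}, and Piguet and Stein \cite{PS}, it was proved for large $n$ and $d=\Omega(n)$ by Hladk\'y and Piguet \cite{HP} and by Cooley \cite{Coo}. Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi \cite{HKPSSS} proved an approximate version for all graphs, in four papers of about 200 pages in total.

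The formula for paths suggests that the relevant parameter is the size of the smaller colour class. The following conjecture makes this precise. The case $r=\frac12$ is the Loebl--Koml\'os--S\'os conjecture.

\begin{conj}[Simonovits; see \cite{KPR,Roz}]\label{conj}
Let $0<r\le\frac12$, and let $T$ be a tree with at most $k+1$ vertices and a colour class of size at most $r(k+1)$. Then every $n$-vertex graph with at least $rn$ vertices of degree at least $k$ contains $T$.
\end{conj}

Klimo\v{s}ov\'a, Piguet and Rozho\v{n} \cite{KPR} proved an approximate version for $k=\Omega(n)$. Pokrovskiy \cite{Pok} extended it to sparse graphs for trees of bounded maximum degree. The recent proof of the Erd\H{o}s--S\'os conjecture by GPT-6 Astra (see \cite{RS}) does not settle the problem, because the graphs in Conjecture~\ref{conj} can have average degree well below $k$.

Our main result needs no assumption on the density of the graph or on the degrees of the tree.

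\begin{thm}\label{main}
For every $\eps>0$ there is $d_0$ such that the following holds for $d\ge d_0$. Let $T$ be a tree with $1\le e(T)\le d$ and with a colour class of size $a\le(\frac12-\eps)d$. Then every $n$-vertex graph with at least $(1+\eps)an/d$ vertices of degree at least $d$ contains $T$.
\end{thm}

Applying this with $\eps/8$ in place of $\eps$, and with $d=\lceil(1+\eps)k\rceil$ or $d=k$, we obtain Conjecture~\ref{conj} asymptotically and uniformly in $r$.

\begin{corollary}\label{cor}
Let $0<\eps\le1$, let $k\ge k_0(\eps)$, and let $r$ and $T$ be as in Conjecture~\ref{conj}. An $n$-vertex graph contains $T$ in each of the following cases:
\begin{itemize}
\item[(i)] it has at least $rn$ vertices of degree at least $(1+\eps)k$;
\item[(ii)] $r\le\frac12-\eps$ and it has at least $(1+\eps)rn$ vertices of degree at least $k$.
\end{itemize}
\end{corollary}

Part (i) contains the results of \cite{KPR,Pok} just mentioned and, for $r=\frac12$, the main theorem of \cite{HKPSSS}. None of these is used in our proof. We do not prove the exact form of Conjecture~\ref{conj}.

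The proof has two parts. The first turns fractional embeddings into actual ones, in graphs of any density. We take regular pairs that are only edge-disjoint and let each vertex choose one of them at random, so no partition of the sparse graph into clusters is needed. The second part obtains a fractional embedding from one maximum flow. The space required by a piece of the tree is a weighted harmonic mean of two of its parameters, and the concavity of this mean lets us add up the requirements.

Several ideas come from earlier work. Cutting the tree into seeds and shrubs goes back to \cite{AKS}, and our version is close to that of \cite{HP}. The separate treatment of huge degrees, dense spots and expanding parts follows \cite{HKPSSS}, where it is credited to Ajtai, Koml\'os, Simonovits and Szemer\'edi. The structure sought in Section~\ref{sec:conf} is modelled on those of \cite{PS,KPR}. Unbalanced fractional matchings were used to embed trees in dense graphs by Davoodi, Piguet, \v{R}ada and Sanhueza-Matamala \cite{DPRS}.

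Section~\ref{sec:ext} gives lower bounds. Sections~\ref{sec:emb} and~\ref{sec:conf} contain the two parts described above, and Section~\ref{sec:proof} combines them to prove Theorem~\ref{main}. Section~\ref{sec:q} discusses two related questions.

\section{Extremal graphs}\label{sec:ext}

\begin{lemma}\label{lower}
Let $T$ be a tree with matching number $\nu$ whose smaller colour class has size $a$. For $n>d\ge e(T)\ge1$,
\[
\phi(n,d,T)>\max\Big\{(\nu-1)\Big\lfloor\frac n{d+1}\Big\rfloor,\ (a-1)\Big\lfloor\frac n{d+a-1}\Big\rfloor\Big\}.
\]
\end{lemma}

\begin{proof}
Join a clique of order $\nu-1$ completely to an independent set of order $d+2-\nu$. This graph has $\nu-1$ vertices of degree $d$ and no matching of size $\nu$, so it does not contain $T$. Neither does $K_{a-1,d}$. Take disjoint copies of either graph and add isolated vertices.
\end{proof}

For paths the first graph is the graph $H_{d,k}$ of \cite{LMN}. When $a$ and $n/d$ tend to infinity, the lemma shows that Theorem~\ref{main} is asymptotically sharp for every tree with $\nu=a$. Such trees exist for all sizes of the two colour classes. The theorem is also asymptotically sharp for every tree with $a=o(d)$.

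\section{Preliminaries and some embedding lemmas}\label{sec:emb}
We write $\deg(v,U)$ for the number of neighbours of $v$ in $U$, and $e(U,U')=\sum_{v\in U}\deg(v,U')$. An \emph{arc} is an ordered pair $(u,v)$ of adjacent vertices, with \emph{tail} $u$ and \emph{head} $v$. Constants in a hierarchy $x\ll y\ll\cdots$ are chosen from right to left, each sufficiently small in terms of the previous ones.

We use Chernoff's bound, the Lov\'asz Local Lemma, the max-flow min-cut theorem and Szemer\'edi's regularity lemma. We also use the following standard fact. Take a $\rho$-regular pair whose sides tend to infinity, and keep each vertex independently, with a probability that is constant on each side and bounded away from zero. Then with high probability the density changes by $o(1)$ and the new pair is $\rho'$-regular, where $\rho'$ depends only on $\rho$ and tends to $0$ with $\rho$. This follows from the characterization of regularity by degrees and codegrees \cite{ADLRY}.

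From now on $T$ is a tree with $1\le e(T)\le d$ and colour classes $T_0,T_1$. The graph $G$ has $n$ vertices, some of which are designated as \emph{large}. We say that $G$ \emph{almost contains} $T$ if, after deleting some leaves of $T$, we can embed the rest in $G$ so that the neighbours of the deleted leaves go to large vertices.

\subsection{Seeds, shrubs and plans}
Let $1/d\ll\tau\ll1$, and put $s=\lceil50/\tau\rceil$.

\begin{lemma}\label{cut}
There are sets $W,W_0,W_1\subseteq V(T)$ of size at most $s$ such that $W$ meets both colour classes and the following hold for $i\in\{0,1\}$.
\begin{itemize}
\item[(i)] $W\subseteq W_i$. Each component of $T-W_i$ has at most $\tau d$ vertices and at most two neighbours in $W_i$. If it has two, they are at distance at least $8$.
\item[(ii)] Each component of $T-W$ with only one neighbour in $W$ is also a component of $T-W_i$. All other components of $T-W_i$ have all their neighbours in $T_i$.
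\end{itemize}
\end{lemma}

\begin{proof}
Root $T$, and repeatedly select a lowest vertex whose subtree has more than $\tau d$ vertices and cut this subtree off. Select two adjacent vertices as well, and then the branch vertices of the smallest subtree containing the selected vertices. At most $6/\tau$ vertices are now selected, and they divide that subtree into fewer than $6/\tau$ paths. Obtain $W$ by adding all vertices of those paths that have length at most $8$. On each longer path, for each end not in $T_i$, add the next vertex of the path. This gives $W_i$.
\end{proof}

In the \emph{$i$-cut} of $T$ we root $T$ in $W\cap T_i$ and call the vertices of $W_i$ \emph{seeds}. A component of $T-W_i$ that is a single vertex of $T_1$ is a \emph{loose leaf}. The other components are \emph{shrubs}. A shrub $F$ is rooted at its top vertex and is \emph{attached} to the parent of that vertex. It has \emph{type} $j$ if this seed lies in $T_j$. It is \emph{internal} if it is also adjacent to a second, \emph{lower} seed, and is an \emph{end} shrub otherwise. The end shrubs that are components of $T-W$ are \emph{outer}, and all other shrubs are \emph{inner}. So the outer shrubs do not depend on $i$, and all inner shrubs have type $i$.

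Let $\ell(F)$ be the number of vertices of $F$, and $a(F)$ the number of them in $T_0$, where in both counts the lower seed of an internal shrub is treated as a vertex of $F$. Let $F^-$ be obtained from $F$ by deleting the leaves of $T$ that lie in $T_1$. Every vertex of $F^-$ in $T_1$ has a child, so
\begin{equation}\label{trim}
\text{each colour class of $F^-$ has at most $a(F)$ vertices.}
\end{equation}
To \emph{embed} a shrub means to embed either $F$, or $F^-$ with its vertices in $T_0$ on large vertices, respecting the edges to the seeds.

\begin{dfn}
Let $G_0\subseteq G$, and let $F$ be a shrub attached to a seed placed at $z\in V(G_0)$. A \emph{$K$-plan} for $F$ in $G_0$ is a random triple $(u,v,F')$, with $zu,uv\in E(G_0)$ and $F'\in\{F,F^-\}$, in which each arc $(u,v)$ has probability at most $K/d^2$. The triple \emph{sends} the colour class of the root of $F'$ to $u$ and the other class to $v$. If $F'\ne F$, the class contained in $T_0$ must be sent to a large vertex. The \emph{load} of the plan at a vertex is the expected number of vertices sent to it.
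\end{dfn}

A family of plans has \emph{load at most $q$} if their loads sum to at most $q$ at every vertex.

\subsection{Channels}
In this subsection $G_0\subseteq G$ has maximum degree at most $Kd$, and
\begin{equation}\label{hier}
1/d\ll\tau\ll\mu\ll\rho\ll\xi\ll\gamma\ll\sigma\ll\theta\ll1/K\le1/3 .
\end{equation}
We write $N(z)$ for the neighbourhood of $z$ in $G_0$.

Fix a maximal family of edge-disjoint $\rho$-regular bipartite subgraphs of $G_0$ such that each has sides $P,Q$ with $\mu d\le|P|=|Q|\le\gamma d$, has minimum degree at least $\gamma|P|$, and has no side containing both a large and a non-large vertex. Each member gives two \emph{channels} $(P,Q)$ and $(Q,P)$, consisting of its arcs from the first side to the second. By the regularity lemma and maximality, any $2K^2d/\sigma$ vertices span at most $\theta d^2$ edges of $G_0$ outside the family. By edge-disjointness, for every vertex $v$,
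\begin{equation}\label{sumP}
\sum_{(P,Q):\,v\in Q}|P|\le Kd/\gamma .
\end{equation}

Let $z\in V(G_0)$. A channel $(P,Q)$ is \emph{thick} for $z$ if $|N(z)\cap P|\ge\xi|P|$. Only boundedly many channels are thick for $z$, since each contains $\Omega(d^2)$ arcs with tails in $N(z)$. A vertex $v$ is \emph{remote} from $z$ if $|N(v)\cap N(z)|\le\sigma d$. A vertex $u\in N(z)$ is an \emph{exit} of $z$ if $N(u)$ contains at least $\theta d$ remote vertices, and $z$ is \emph{open} if it has at least $\theta d$ exits. An arc $(u,v)$ of $G_0$ with $u\in N(z)$ is \emph{good} for $z$ if either $z$ is open and $u$ is an exit, or $u$ is not an exit and the arc lies in a channel that is thick for $z$.

\begin{lemma}\label{good}
If $K$-plans of load at most $1-1/K$ are conditioned on using good arcs, they become $2K$-plans of load at most $1-1/(2K)$.
\end{lemma}

\begin{proof}
We count the arcs with tail in $N(z)$ that are not good. At most $\theta Kd^2$ of them start at an exit, and at most $\theta Kd^2$ others have a remote head. At most $K^2d/\sigma$ vertices are not remote. Hence at most $2\theta d^2$ of the remaining arcs lie in no channel, and by \eqref{sumP} at most $(K^2d/\sigma)(\xi Kd/\gamma)\le\theta d^2$ lie in channels that are not thick. So a plan uses a good arc with probability at least $1-3\theta K^2$.
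\end{proof}

Call $G$ \emph{$K$-robust} if, for every $U\subseteq V(G)$, some subgraph of $G-U$ with all degrees at least $d/K$ contains all but at most $K|U|$ vertices of $G$.

Suppose that some shrubs have plans, and that each internal shrub $F$ among them is assigned a version $F'\in\{F,F^-\}$ and a channel, which occur together in its plan. We call this assignment \emph{fair} if each channel is thick for the images of both seeds of its shrub, and the number of non-root vertices assigned to any side of any channel exceeds its expectation under these plans by at most $\tau^{1/3}d$.

\begin{lemma}\label{shrubs}
Let $G$ be $K$-robust, and let $U\subseteq V(G)\setminus V(G_0)$ with $|U|\le d+1$. Suppose that some seeds are placed on distinct vertices of $G-U$. Let $\mathcal F$ be a family of shrubs whose adjacent seeds are placed in $G_0$. Suppose that the shrubs of $\mathcal F$ have $2K$-plans in $G_0$ that use only good arcs and have load at most $1-1/(2K)$, and that the internal ones have a fair assignment. Then all shrubs of $\mathcal F$ can be embedded in $G-U$, disjointly from each other and from the seeds.
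\end{lemma}

\begin{proof}
We identify seeds with their images. For a seed $z$, let $t_z$ be $1/s$ plus $1/d$ times the total order of the shrubs of $\mathcal F$ attached to $z$. Then $\sum t_z\le3$. For a channel $c=(P,Q)$ put $q_c=\xi|P|^2/d\ge\xi\mu^2d$.

\emph{Step 1: assigning the end shrubs.} Sample a triple from the plan of each end shrub, independently. If the tail is an exit, the shrub \emph{escapes}. Otherwise it is assigned the sampled version and the channel containing the arc. Consider the numbers of non-root vertices assigned in this way to the sides of the channels. Their variances sum to at most $\sum|F|^2\le2\tau d^2$. The numbers of end shrubs at a given seed that use a given channel, or escape, have variances summing to at most $d+1$. So we can fix an outcome in which the former numbers are within $\tau^{1/3}d$ of their expectations, and the latter within $d^{2/3}$.

\emph{Step 2: distributing the vertices.} For each channel $c=(P,Q)$ that is thick for some seed, we form sets $P_c\subseteq P$ and $Q_c\subseteq Q$ for non-root vertices. For each seed $z$ for which $c$ is thick, we form a set $R_{z,c}\subseteq N(z)\cap P$ for roots. For each open seed $z$, we form a set $R_z$ of exits of $z$, for the roots of escaping shrubs.

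Each vertex $w$ of $G_0$ independently joins at most one of these sets. The probability of joining a set for which $w$ is eligible is the sum of two terms. The first is the expected number of tree vertices of the corresponding kind that the plans send to $w$. The second is a reserve, equal to $\xi|P|/d$ for $P_c$ and $Q_c$, to $\xi t_z|P|/d$ for $R_{z,c}$, and to $\theta t_z$ for $R_z$. By \eqref{sumP}, the probabilities at $w$ sum to at most $1-1/(2K)+5\xi K/\gamma+3\theta<1$. Afterwards we remove the seeds from all sets. With high probability the following hold.
\begin{itemize}
\item[(a)] The sizes of $P_c$ and $Q_c$ exceed the numbers of vertices assigned to them by at least $q_c/2$. The excess is at least $\xi t_zq_c/2+2s$ for $R_{z,c}$, and at least $\theta^2t_zd/2$ for $R_z$.
\item[(b)] If $Q'\subseteq Q_c$ and $|Q'|\ge\xi^2q_c$, then at most $\xi^2q_c$ vertices of $P_c$, and at most $\xi^2t_zq_c$ vertices of $R_{z,c}$, have fewer than $\gamma|Q'|/2$ neighbours in $Q'$. The statement about $P_c$ also holds with $P_c$ and $Q_c$ exchanged.
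\item[(c)] If $v$ is remote from an open seed $z$, then $|N(v)\cap R_z|\le4K^2t_z\sigma d$.
\end{itemize}
Indeed, there are boundedly many sets, so (a) follows from Chernoff's bound, fairness and Step~1. Every arc has probability at most $2K/d^2$ in a plan. Hence a vertex joins $P_c$ or $Q_c$ with probability at most $4K|P|/d$, joins $R_{z,c}$ with probability at most $4Kt_z|P|/d$, and joins $R_z$ with probability at most $3K^2t_z$. The last bound gives (c), as only $O(d^2)$ vertices $v$ matter. The first two allow us to couple $P_c,Q_c,R_{z,c}$ with binomial random supersets in $P,Q,P$, of expected sizes $4Kq_c/\xi$, $4Kq_c/\xi$ and $4Kt_zq_c/\xi$. These supersets inherit regularity, which gives (b) because $\rho\ll\xi$.

\emph{Step 3: shrubs in channels.} We embed these one at a time. Let $F'$ be attached to $z$ and assigned to $c$. By (a), at least $q_c/2$ vertices of each of $P_c,Q_c$ are unused. By (b), after discarding at most $\xi^2q_c$ of them on each side, we have sets $P',Q'$ spanning a bipartite graph of minimum degree at least $\gamma q_c/5$. Again by (a) and (b), some unused vertex of $R_{z,c}$ has at least $\gamma q_c/5$ neighbours in $Q'$. Place the root there. An end shrub can now be completed greedily in $P'\cup Q'$, since $\tau d$ is much smaller than $\gamma^2q_c$.

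If the shrub is internal with lower seed $z'$, let $v_0\dots v_l$ be the path from its root to the parent of $z'$. Here $l\ge6$ is even. Place $v_l$ on an unused vertex of $R_{z',c}$ whose neighbourhood $Q^*$ in $Q'$ has size at least $\gamma q_c/5$. Embed $v_1,\dots,v_{l-3}$ greedily. By (b), we can place $v_{l-2}$ on a vertex with at least $\gamma|Q^*|/2$ neighbours in $Q^*$, and then $v_{l-1}$ in $Q^*$. Complete the shrub greedily. In both cases, if $F'\neq F$ then the side receiving $T_0$ contains a large vertex, so all its vertices are large.

\emph{Step 4: escaping shrubs.} These are embedded whole, one at a time. Let $F$ be attached to $z$. Delete $U$, all used vertices and all the sets $R_{z'}$. We may assume that these are at most $5d$ vertices, since the sets $R_{z'}$ have expected total size at most $d+1+3\theta Kd$. The remaining graph has a subgraph $O$ with all degrees at least $d/K$ that misses at most $5Kd$ vertices of $G$. Each vertex of $R_z$ has at least $\theta d$ remote neighbours. So by (c), at most
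\[
\frac{5Kd\cdot4K^2t_z\sigma d}{\theta d/2}<\frac{\theta^2t_zd}2
\]
vertices of $R_z$ have fewer than $\theta d/2$ neighbours in $O$. By (a), some other vertex of $R_z$ is unused. Place the root there and embed the rest of $F$ greedily in $O$.
\end{proof}

Lemmas~\ref{good} and~\ref{shrubs} give the following.

\begin{corollary}\label{ends}
Let $G$, $U$ and the seeds be as in Lemma~\ref{shrubs}. Any family of end shrubs having $K$-plans in $G_0$ of load at most $1-1/K$ can be embedded in $G-U$, disjointly from each other and from the seeds.
\end{corollary}

\subsection{Placing the seeds}
When neighbourhoods expand, internal shrubs can be embedded inside a sparse random set.

\begin{lemma}\label{skeleton}
Let $1/d\ll1/s,\tau',\sigma$ and $\tau',\sigma\ll\theta\ll1/K$. Let $G_0$ be the subgraph of $G$ induced by the vertices of degree at most $Kd$. Let $X\subseteq V(G)$ and $Y\subseteq V(G_0)$, with $\sum_{x\in X}\deg x\ge\theta dn$. Suppose that for each $x\in X$:
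\begin{itemize}
\item $\deg x\ge\theta d$ and $\deg(x,Y)\ge\theta\deg x$;
\item there is a set $E_x$ of at least $\theta d\deg x$ arcs of $G_0$ whose tails are adjacent to $x$, and no vertex is the head of more than $\sigma\deg x$ of them.
\end{itemize}
Let $T'$ be a subtree of $T$, rooted in a set $W'\subseteq V(T')$ of size at most $s$. Suppose that $T'-W'$ has at most $2s$ components, each with at most $\tau'd$ vertices and with all its neighbours in $T_i$. Then $T'$ embeds in $G$ with $W'\cap T_i$ in $X$ and $W'\setminus T_i$ in $Y$, so that the image $U$ of $T'-W'$ satisfies $\deg(v,U)\le2\theta\deg v+2\sqrt d$ for all $v\in V(G)$.
\end{lemma}

\begin{proof}
Choose $\tau',\sigma\ll\theta'\ll\theta$. Start with $X'=X$, $Y'=Y$ and the set $E$ of all arcs of $G_0$. Apply the following rules for as long as they change anything.
\begin{itemize}
\item If a vertex has fewer than $\theta'd$ outgoing arcs in $E$, or fewer than $\theta'd$ neighbours in $X'$, delete its outgoing arcs. If it has fewer than $\theta'd$ incoming arcs in $E$, delete those.
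\item Delete from $Y'$ any vertex with fewer than $\theta'd$ neighbours in $X'$.
\item Delete from $X'$ any $x$ that has lost half of $E_x$ or half of its neighbours in $Y$.
\end{itemize}
There are at most $2\theta'Kd^2n$ pairs $(x,e)$ such that $e\in E_x$ is deleted while $x\in X'$. Likewise, the vertices of $X'$ lose at most $\theta'dn$ neighbours in $Y'$ in total. So the vertices deleted from $X'$ have total degree at most $6K\theta'dn/\theta$, and $X'$ stays nonempty. For $x\in X'$, let $R_x$ be the set of vertices that are tails of at least $\theta d/4$ arcs of $E_x\cap E$. Then $|R_x|\ge\theta\deg x/(4K)$.

Consider the following subsets of $V(G_0)$: the neighbourhoods of vertices of $G$ in $V(G_0)$, in $X'\cap V(G_0)$ and in $Y'$; the in- and out-neighbourhoods in $E$; the out-neighbourhoods in each $E_x\cap E$; and the sets $R_x$. Each vertex lies in $O(d^2)$ of them. Split those of size at least $\sqrt d$ into blocks of size between $\sqrt d$ and $3\sqrt d$, and sample vertices of $G_0$ with probability $\theta$. By Chernoff's bound and the Local Lemma, there is $V_0\subseteq V(G_0)$ containing a proportion between $\theta/2$ and $2\theta$ of every block, and hence of every such set.

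We embed $T'$ from the root down. The at most $3s$ vertices that lie in $W'$ or are roots of components go outside $V_0$, and all others go inside $V_0$. This gives the bound on $\deg(v,U)$. In each component, the colour class of the root will go to tails of arcs of $E$. These tails, and the vertices of $Y'$, have $\Omega(d)$ neighbours in $X'\setminus V_0$. The vertices of $X'$ have $\Omega(d)$ neighbours in $Y'\setminus V_0$. So the vertices of $W'$ can always be placed.

It remains to embed a component whose parent is at $x\in X'$. View the arcs of $E$ inside $V_0$ as a bipartite graph between tails and heads. It has minimum degree at least $m=\theta\theta'd/2$ and maximum degree at most $Kd$. Delete both copies of each used vertex, and then repeatedly delete vertices of degree less than $m/4$. The set $Z$ deleted in this second stage satisfies $m|Z|\le3Kd^2+m|Z|/2$. So at most $7Kd^2/m$ vertices are deleted altogether.

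Each vertex of $R_x$ is the tail of at least $\theta^2d/8$ arcs of $E_x\cap E$ with heads in $V_0$. The number of vertices of $R_x$ that lose half of these heads is at most
\[
\frac{(7Kd^2/m)\,\sigma\deg x}{\theta^2d/16}<\frac{|R_x|}4 .
\]
Hence some unused vertex of $R_x\setminus V_0$ keeps at least $\theta^2d/16$ of them. Place the root there and embed the rest of the component greedily in the remaining bipartite graph.
\end{proof}

We can now pass from plans to the whole tree.

\begin{lemma}\label{whole}
Let $1/d\ll\tau\ll1/K\le1/3$. Let $G$ be $K$-robust, and let $G_0$ be induced by the vertices of degree at most $Kd$. Let $X_0,X_1\subseteq V(G_0)$ satisfy $e(X_0,X_1)\ge dn/K$, with all vertices of $X_0$ large. Fix $i\in\{0,1\}$, and for each internal shrub of the $i$-cut and each $x\in X_i$ fix a $K$-plan in $G_0$ at $x$. Suppose that, whenever the seeds in $T_0$ are placed in $X_0$ and those in $T_1$ in $X_1$, the end shrubs have $K$-plans in $G_0$ such that all plans together have load at most $1-1/K$. Then $G$ almost contains $T$.
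\end{lemma}

\begin{proof}
Choose constants as in \eqref{hier} and channels in $G_0$. Put $Y=X_{1-i}$. At least $n/(2K^2)$ vertices of $X_i$ have at least $d/(2K)$ neighbours in $Y$. Among them take a set $X$ of at least $n/(4K^2)$ vertices that are either all open or all not open. Loose leaves are adjacent to seeds in $T_0$, so it suffices to embed the seeds and shrubs.

Suppose first that the vertices of $X$ are open. Let $E_x$ consist of the arcs from exits of $x$ to vertices remote from $x$. Apply Lemma~\ref{skeleton}, with $\theta^3$, $2K\sigma$, $\tau$ in place of $\theta$, $\sigma$, $\tau'$, to the subtree formed by the seeds and internal shrubs. Each plan of an end shrub uses a vertex of the resulting set $U$ with probability at most $6\theta^3K^3$. Condition on this not happening, and apply Corollary~\ref{ends} to $G_0-U$ with $2K$ in place of $K$.

Now suppose that no vertex of $X$ is open. Repeatedly delete from $Y$ any vertex with fewer than $\sqrt d$ neighbours in $X$, and from $X$ any vertex with fewer than $\sqrt d$ neighbours in $Y$. Also, whenever a channel is thick for fewer than $\sqrt d$ vertices of $X$, delete those vertices from $X$. Deletions from $Y$ destroy at most $n\sqrt d$ edges to the current set $X$, and there are $O(n/d)$ channels. So only $O(n/\sqrt d)$ vertices leave $X$, and $X$ stays nonempty.

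Condition all plans on using good arcs, and place the seeds on distinct vertices from the root down. A seed whose parent is a seed goes to a neighbour of the parent's image, in $X$ or $Y$ as appropriate. On reaching an internal shrub attached at $x\in X$, sample a triple from its plan. The arc lies in a channel that is thick for $x$. Assign this channel and the sampled version to the shrub, and place the lower seed on an unused vertex of $X$ for which the channel is also thick.

For each internal shrub, record the numbers of non-root vertices it assigns to the sides of the channels, and subtract their expectations under its plan. These vectors are martingale differences, so the expected squared norm of their sum is at most $\sum|F|^2\le2\tau d^2$. Hence some outcome is fair. Lemmas~\ref{good} and~\ref{shrubs} finish the proof.
\end{proof}

\section{Configurations and plans}\label{sec:conf}
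In this section
\[
1/d\ll\delta\ll\alpha_0\ll\kappa\le r\le\tfrac12-\kappa,\qquad \lambda=\frac{1-r}r,\qquad D_0=\lceil(1-2\delta)d\rceil,\qquad D=(1-2\delta)D_0 .
\]
We are given $G_0\subseteq G$ and a set $M$ of at least $(r+\kappa)n$ large vertices, each of degree at least $D_0$ in $G_0$. All adjacencies refer to $G_0$.

A \emph{fan} at $x$ is a nonnegative weighting of the arcs with tail adjacent to $x$ and head in $M$, in which every arc has weight at most $1/(\delta^2D)$ and the arcs meeting any one vertex have total weight at most $1$.

\begin{dfn}
Let $0<\alpha\le1$ and $t=\alpha rD$. A pair $X_0\subseteq M$, $X_1\subseteq V(G_0)$ is an \emph{$\alpha$-configuration} if there are $M'\subseteq M$ and $h\ge0$ such that
\begin{itemize}
\item[(C1)] each $x\in X_0$ has a fan of total weight $t$, of which at most $h$ is on arcs with tails in $M'$;
\item[(C2)] if $\alpha<1$, then $\deg(x,M')\ge D-\lambda t+h$ for each $x\in X_0$;
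\item[(C3)] $\deg(y,M')\ge rD+h$ for each $y\in X_1$.
\end{itemize}
\end{dfn}

\begin{lemma}\label{config}
For some $\alpha\ge\alpha_0$ there is an $\alpha$-configuration with $e(X_0,X_1)\ge\delta^2Dn$.
\end{lemma}

\begin{proof}
Choose $\alpha_0\ll\beta\ll\kappa$. Put $r_1=r+\kappa/2$ and $\lambda_1=(1-r_1)/r_1$, so that $1\le\lambda_1\le\lambda$. Let $S=V(G_0)\setminus M$. Then $\lambda_1|M|-|S|\ge|M|/r_1-n\ge\kappa n$. Call a vertex \emph{rich} if it has at least $r_1D_0$ neighbours in $M$, and \emph{poor} otherwise. We write $Z^p$ for the set of poor vertices in a set $Z$.

Take a maximum flow from $S$ to $M$ along the edges between them, in which each vertex of $S$ sends at most $1$, each vertex of $M$ receives at most $\lambda_1$, and each edge carries at most $\lambda_1/(\delta D_0)$. A minimum cut gives partitions $S=S_0\cup S_1$ and $M=M_0\cup M_1$ with the following properties. Each vertex of $S_1$ sends $1$, all of it to $M_1$. Each vertex of $M_0$ receives $\lambda_1$. All edges between $S_0$ and $M_1$ are saturated, so
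\begin{equation}\label{S0}
\deg(x,S_0)\le\delta D_0\qquad\text{for all }x\in M_1 .
\end{equation}
Let $Z$ be the set of vertices in $M_1$ with at least $\beta D_0$ rich neighbours.

\medskip
\emph{Case 1: $|Z|\ge\beta n$.} Let $M'=M$, and let $X_1$ be the set of rich vertices. We will choose $X_0\subseteq Z$ with $|X_0|\ge\delta\beta n/4$, which gives the required number of edges.

Suppose that at least half of the vertices $x\in Z$ have $\deg(x,S_1)\ge\lambda\alpha_0rD$. Divide $[\lambda\alpha_0rD,\infty)$ into at most $2/\delta$ intervals, namely $[\lambda rD,\infty)$ and intervals of length at most $\delta D_0$. Let $X_0$ consist of the $x\in Z$ for which $\deg(x,S_1)$ lies in the most popular interval, and let $\lambda t$ be the left end of that interval. For $x\in X_0$, the flow leaving its neighbours in $S_1$, divided by $\lambda$, is a fan of weight at least $t$. Scaling it down gives (C1) with $h=0$. If $t<rD$, then \eqref{S0} gives $\deg(x,M)\ge D_0-2\delta D_0-\lambda t$, which is (C2). Condition (C3) is clear.

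Otherwise a set $Z'\subseteq Z$ of at least $\beta n/2$ vertices has $\deg(x,S_1)<\alpha_0D$, and hence $\deg(x,M)\ge(1-\alpha_0)D$. The vertices with fewer than $\beta D_0/8$ neighbours in $M$ receive at most $\beta D_0n/8\le D_0|Z'|/4$ edges from $Z'$. So at least half of the vertices of $Z'$ have at least $D_0/2$ neighbours $u$ with $\deg(u,M)\ge\beta D_0/8$. Let these form $X_0$, and put $t=h=\lfloor\beta D_0/16\rfloor$. For $x\in X_0$ take a set $B$ of $t$ such neighbours. Each $u\in B$ has at least $t$ neighbours in $M\setminus B$; spread weight $1$ evenly over the arcs from $u$ to them. This is a fan, so (C1) holds. Condition (C2) holds because $(\lambda-1)t\ge4\kappa t\ge\alpha_0D$, and (C3) holds because $t\le\kappa D_0/2$.

\medskip
\emph{Case 2: $|Z|<\beta n$.} We take $\alpha=1$, $h=0$ and $M'=M_0$. Let $X_1$ be the set of vertices outside $M_0$ with at least $rD_0$ neighbours in $M_0$. Then (C3) holds.

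For $v\in S$, let $c(v)$ be $1$ minus the flow from $v$ to $M_0$. Thus $c(v)=1$ on $S_1$, and
\[
\sum_{v\in S}c(v)=|S|-\lambda_1|M_0|\le\lambda_1|M_1|-\kappa n .
\]
For $x\in M_0$, let $C(x)$ be the sum of $c(v)$ over the neighbours $v$ of $x$ in $S\setminus X_1$. In the sum $\sum_{x\in M_0}C(x)+e(M_1,S_1^p)$, each $v\in S$ contributes at most $r_1D_0c(v)$. Indeed, a vertex of $S_1^p$ contributes at most $\deg(v,M)$, any other vertex of $S\setminus X_1$ contributes $c(v)\deg(v,M_0)$, and the rest contribute nothing. Therefore
\begin{equation}\label{up}
\sum_{x\in M_0}C(x)+e(M_1,S_1^p)\le(1-r_1)D_0|M_1|-r_1\kappa D_0n .
\end{equation}

Now let $z\in M_1\setminus Z$. By \eqref{S0}, at least $(1-2\beta)D_0$ neighbours of $z$ lie in $S_1^p\cup M_0^p\cup M_1^p$. If $z$ is poor, fewer than $r_1D_0$ of them lie in $M$. If $z$ is rich and $z\notin X_1$, fewer than $r_1D_0$ of them lie in $M_0$. Moreover, at most $2\beta D_0n$ edges join $M_1^p$ to rich vertices of $M_1$, because a vertex of $M_1^p\setminus Z$ meets fewer than $\beta D_0$ of these edges and a vertex of $Z^p$ fewer than $D_0$. Summing over $z$ gives
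\begin{equation}\label{down}
e(M_1,S_1^p)+e(M_1\cap X_1,M_0^p)\ge(1-r_1)D_0|M_1|-5\beta D_0n .
\end{equation}
By \eqref{up} and \eqref{down},
\[
\sum_{x\in M_0^p}\big(\deg(x,M_1\cap X_1)-C(x)\big)\ge\beta D_0n .
\]
Let $X_0$ be the set of $x\in M_0^p$ whose term is positive. Then $e(X_0,X_1)\ge\beta D_0n$.

It remains to build a fan at $x\in X_0$. Start with the flow to $M_0$ from the neighbours of $x$ in $S\setminus X_1$, divided by $\lambda_1$. This is a fan of weight $t_0=(\deg(x,S\setminus X_1)-C(x))/\lambda_1$. Since $\lambda_1\ge1$ and $x$ is poor,
\[
t_0+\deg(x,X_1)\ge\deg(x,S)/\lambda_1\ge r_1D_0 .
\]
If $t_0\ge rD$, scale down. Otherwise take the neighbours $u\in X_1$ of $x$ in turn. As long as the fan has weight at most $rD$, the neighbours of $u$ in $M_0$ have total unused capacity at least $rD_0-rD=2\delta rD_0$. Spread weight $1$ over the arcs from $u$ to them, in proportion to their unused capacities. Stop when the total weight is exactly $rD$, using less than $1$ in the last step if necessary. All tails lie outside $M_0$ and all heads inside it, so (C1) holds.
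\end{proof}

Fix an $\alpha$-configuration with $\alpha\ge\alpha_0$. For $A,\Lambda>0$ define
\[
p(A,\Lambda)=\Big(\alpha\,\frac{rD}A+(1-\alpha)\frac D\Lambda\Big)^{-1},
\]
and put $p(0,0)=0$. This is a weighted harmonic mean of $A/(rD)$ and $\Lambda/D$, so it lies between them. It is nondecreasing, homogeneous and concave, and hence superadditive.

\begin{lemma}\label{plans}
Let $\mathcal F$ be a nonempty family of shrubs, where those of type $j$ are attached to seeds placed in $X_j$. Put $A=\sum_{F\in\mathcal F}a(F)$ and $\Lambda=\sum_{F\in\mathcal F}\ell(F)$. Suppose that $q\ge p(A,\Lambda)$ if $\mathcal F$ contains a shrub of type $0$, and that $q\ge A/(rD)$ if it contains a shrub of type $1$. Then the shrubs of $\mathcal F$ have $\delta^{-4}$-plans in $G_0$ of load at most $(1+\delta)q$.
\end{lemma}

\begin{proof}
Let $A_j$ and $\Lambda_j$ be the contributions of type $j$ to $A$ and $\Lambda$. Put $f=\min\{1,qt/A_0\}$, with $f=1$ if $A_0=0$. If $f<1$, then $\alpha<1$, and $q\ge p(A,\Lambda)$ gives
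\begin{equation}\label{hm}
(1-\alpha)qD\ge\Lambda\Big(1-\frac{fA_0}A\Big)=(1-f)\Lambda+fA_1\frac\Lambda A .
\end{equation}
Give each vertex capacity $(1+\delta)q$. We build the plans in four stages.

\emph{Stage 1.} With probability $f$, a shrub $F$ of type $0$ takes the version $F^-$ and an arc chosen in proportion to the fan at its seed. This sends $T_0$ to $M$. By \eqref{trim}, the resulting load is at most $fA_0/t\le q$ at every vertex, and at most $fA_0+qh$ on $M'$ in total.

\emph{Stage 2.} Take the shrubs $F$ of type $1$ in turn. Each uses the version $F^-$ and chooses its tail among the neighbours of its seed in $M'$, in proportion to their unused capacities. This sends $T_0$ to $M'$. If there are such shrubs, the total load on $M'$ stays at most $fA_0+qh+A_1\le q(rD+h)$. By (C3), no capacity is exceeded.

\emph{Stage 3.} Suppose that $f<1$. With the remaining probability $1-f$, each shrub $F$ of type $0$ in turn uses the version $F$ and chooses its tail as in Stage~2. Since $\Lambda\ge A$ and $\Lambda\ge\Lambda_0+A_1$, inequality \eqref{hm} shows that the total load on $M'$ stays at most
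\[
qt+qh+A_1+(1-f)\Lambda_0\le q\big(t+h+(1-\alpha)D\big)=q(D-\lambda t+h).
\]
By (C2), no capacity is exceeded.

\emph{Stage 4.} We still have to choose heads for Stages 2 and 3. We claim that the final load, summed over all vertices, is at most $qD$. By \eqref{trim} it is at most
\[
\min\{\Lambda,\ 2fA+(1-f)\Lambda\}.
\]
If $f=1$, then $A\le qrD$, and the claim follows from $r\le\frac12$. The same argument works if $A_1>0$ and $\Lambda<2A$. In the remaining cases $f<1$ and $A_1\Lambda/A\ge2A_1$. Then $\alpha qD=fA_0/r\ge2fA_0$, and adding \eqref{hm} proves the claim.

Now take the shrubs in turn. Given the tail $u\in M$, choose the head among the at least $D$ neighbours of $u$, in proportion to their unused capacities. By the claim, their total unused capacity exceeds the load still to be placed by at least $\delta qD$. So no capacity is exceeded.

In Stages 2--4, every choice is made from a set of total unused capacity at least $\delta qrD$, so each vertex is chosen with probability at most $2/(\delta rD)$. In Stage 1, each arc has probability at most $1/(\delta^2Dt)$. Hence we have constructed $\delta^{-4}$-plans.
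\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}
We may assume that $\eps\le\frac1{10}$. Let $|T_0|=a$. Suppose that $G^*$ does not contain $T$, although its set $L^*$ of vertices of degree at least $d$ has size at least $(1+\eps)a|V(G^*)|/d$. All vertices that we designate as large will lie in $L^*$. As $T$ has at most $d+1$ vertices, leaves can be added greedily at such vertices. So no subgraph of $G^*$ almost contains $T$.

\begin{claim}
We have $a>\eps^2d/20$.
\end{claim}

\begin{proof}
Put each vertex into a set $Z$ independently with probability $\pi=\eps/4$. The expectation of $e(L^*\setminus Z,Z)-a|Z|-a|L^*|$ is at least
\[
d|L^*|\Big(\pi(1-\pi)-\frac\pi{1+\eps}-\frac ad\Big)\ge d|L^*|\Big(\frac{\eps^2}{16}-\frac ad\Big).
\]
If the claim fails, this is positive. Then for some $Z$, the bipartite graph between $L^*\setminus Z$ and $Z$ has a subgraph of minimum degree greater than $a$. After deleting the leaves in $T_1$, both colour classes of $T$ have at most $a$ vertices. So we can embed the rest greedily with $T_0$ in $L^*$, a contradiction.
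\end{proof}

Put $r=(1+\eps/2)a/d$, $r^+=(1+\eps)a/d$ and $\kappa=\eps^3/400$. Then
\[
\kappa\le r\le\tfrac12-\kappa,\qquad rd\ge a+10\kappa d,\qquad r^+\ge r+10\kappa .
\]
Choose
\[
1/d\ll\tau\ll1/K\ll\tau'\ll\theta\ll1/K'\ll\zeta\ll\delta\ll\alpha_0\ll\kappa ,
\]
and apply Lemma~\ref{cut} with this $\tau$.

In a subgraph of $G^*$, give a vertex of $L^*$ weight $1$ if its degree there is at least $d$, and weight $0$ if its degree is at most $(1-\delta)d$, interpolating linearly in between. Vertices outside $L^*$ have weight $0$. Let $G$ be a minimal nonempty subgraph with average weight at least $r^+$; it exists because $G^*$ has this property. Put $n=|V(G)|$. The vertices of positive weight in $G$ are \emph{large}, and the others are \emph{small}. There are at least $r^+n$ large vertices, each of degree more than $(1-\delta)d$. Small vertices have degree less than $d$.

\begin{claim}\label{crit}
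Every edge of $G$ has a large end of degree at most $d$; in particular $e(G)\le dn$. The edges between small and large vertices have a nonnegative weighting $g\le1/(\delta d)$ whose sum is $r$ at every small vertex and at most $1$ at every large vertex.
\end{claim}

\begin{proof}
An edge with no such end could be deleted without changing any vertex weight. Deleting a set $Z$ of small vertices lowers the total weight by at most $\sum_v\min\{1,\deg(v,Z)/(\delta d)\}$, where $v$ ranges over the large vertices. By minimality this sum is at least $r|Z|$. The max-flow min-cut theorem now gives $g$.
\end{proof}

For any disjoint $Z,U\subseteq V(G)$ we have
\begin{equation}\label{bip}
e(Z,U)\le\tfrac d2|Z|+d|U| .
\end{equation}
Otherwise some nonempty bipartite subgraph has degrees greater than $d/2$ in $Z$ and greater than $d$ in $U$, and $T$ embeds in it greedily with $T_0$ in $U$.

\begin{claim}\label{robust}
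For every $U\subseteq V(G)$, some subgraph of $G-U$ with all degrees at least $d/K$ misses at most $13|U|/r$ vertices of $G$. In particular, $G$ is $K$-robust.
\end{claim}

\begin{proof}
Repeatedly delete vertices of degree less than $d/K$ from $G-U$. Let $Z$ be the set of deleted vertices, and $Z'$ the set of large ones among them. A small vertex of $Z$ has $g$-weight at least $r-1/(\delta K)\ge r/2$ on edges to $U\cup Z'$. Hence $|Z|\le3(|U|+|Z'|)/r$. At most $d|Z|/K$ edges of $G-U$ meet $Z$, so \eqref{bip} gives
\[
(1-\delta)d|Z'|\le\tfrac d2|Z'|+d|U|+2d|Z|/K .
\]
It follows that $|Z'|\le3|U|$ and $|Z|\le12|U|/r$.
\end{proof}

Let $H$ be the set of vertices of degree greater than $Kd$.

\begin{claim}\label{huge}
Fewer than $\zeta dn$ edges meet $H$.
\end{claim}

\begin{proof}
Suppose not. Let $H'\supseteq H$ be the set of vertices of degree greater than $K'd$. By Claim~\ref{crit}, all neighbours of $H'$ are large and have degree at most $d$, and $|H'|\le n/K'$. By \eqref{bip}, at most $4n/K'$ vertices have $0.8d$ or more neighbours in $H'$. The other neighbours of $H$ receive at least $\zeta dn/2$ edges from $H$, and each of them has at least $d/10$ neighbours outside $H'$.

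Let $a_j$ be the number of vertices of $T_0$ in outer shrubs of type $j$, so that $a_0+a_1\le a$. Split these other neighbours of $H$ into the set $Y_1$ of those with at least $a_1+\kappa d$ large neighbours and the set $Y_0$ of the rest. Choose $j$ with $e(H,Y_j)\ge\zeta dn/4$. Let $X$ be the set of $x\in H$ with $\deg(x,Y_j)\ge\zeta\deg x/8$. Then $\sum_{x\in X}\deg x\ge\zeta dn/8$. For $x\in X$, let $E_x$ consist of all arcs of $G-H'$ whose tails are adjacent to $x$. It has at least $\zeta d\deg x/80$ arcs, and each vertex is the head of at most $K'd\le(K'/K)\deg x$ of them.

Take the $i$-cut with $i=1-j$, in which all shrubs of type $j$ are outer. Call a seed in $T_j$ \emph{light} if, together with the shrubs and loose leaves attached to it, it has at most $\tau'd$ vertices. Call the other seeds in $T_j$ \emph{heavy}; there are at most $2/\tau'$ of them. Let $T'$ consist of all seeds, all internal shrubs, and the shrubs and loose leaves at light seeds. Let $W'$ be the set of seeds that are not light. Apply Lemma~\ref{skeleton} with $Y=Y_j$, with $K'$ in place of $K$, and with $\sigma=K'/K$. Let $U$ be the resulting set.

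We next give plans in $G-U$ to the shrubs $F$ at a heavy seed placed at $y$. They always use the version $F^-$.

If $j=1$, choose a set $B$ of $\lceil a_1+\kappa d/2\rceil$ large neighbours of $y$ outside $U$. Since $|B|\le(1-\eps)d/2$, we can choose for each $u\in B$ a set of $\lceil d/2\rceil$ neighbours outside $B\cup U$. Take $u\in B$ uniformly, and then take $v$ uniformly from this set. By \eqref{trim}, the load is at most $a(F)/|B|$.

If $j=0$, then $y$ has at least $d-a_1-2\kappa d$ small neighbours outside $U$. Each of them has $g$-weight at least $r-3\theta/\delta$ in $G-U$. So the arcs of $G-U$ leaving these neighbours have total $g$-weight at least $rd-a_1-2\kappa d\ge a_0+8\kappa d$. Choose one of these arcs in proportion to $g$. By \eqref{trim}, the load is at most $a(F)/(a_0+8\kappa d)$.

In both cases $T_0$ is sent to large vertices, and we obtain $K$-plans of load at most $1-\kappa/2$. The edges used by the plans at one heavy seed, including those at the seed itself, form a graph of maximum degree at most $3d$. So the union of these graphs has maximum degree at most $Kd$, and Corollary~\ref{ends} embeds all shrubs at heavy seeds.

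Only end shrubs attached to vertices of $H$ remain. Embed them one at a time, applying Claim~\ref{robust} to the set of used vertices. A vertex of $H$ has more than $13(d+1)/r$ neighbours, so it has one in the subgraph given by that claim, and the shrub can be embedded there greedily. All remaining loose leaves are adjacent to seeds on large vertices. So $G$ almost contains $T$, a contradiction.
\end{proof}

We now finish the proof. Let $G_0=G-H$, and let $M$ be the set of large vertices of $G_0$ with at most $\delta d$ neighbours in $H$. By Claim~\ref{huge}, $|M|\ge r^+n-2\zeta n/\delta\ge(r+\kappa)n$. So we are in the setting of Section~\ref{sec:conf}, with $D\ge(1-4\delta)d$. Lemma~\ref{config} gives an $\alpha$-configuration $(X_0,X_1)$ with $\alpha\ge\alpha_0$ and $e(X_0,X_1)\ge dn/K$.

Consider the components of $T-W$ with two neighbours in $W$. Let $\Lambda'$ be $s$ plus their total order, and let $A'$ be $s$ plus the number of their vertices in $T_0$. In either cut, the sums of $\ell(F)$ and of $a(F)$ over the inner shrubs are at most $\Lambda'$ and $A'$. Take the $0$-cut if $p(A',\Lambda')\le A'/(rD)$, and the $1$-cut otherwise.

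Apply Lemma~\ref{plans} to each inner shrub $F$ by itself, with $q=p(a(F),\ell(F))$ in the $0$-cut and $q=a(F)/(rD)$ in the $1$-cut. The resulting plan depends only on $F$ and on the position of the seed to which it is attached. By superadditivity, wherever the seeds are placed, these plans have load at most
\[
(1+\delta)\min\Big\{\frac{A'}{rD},\ p(A',\Lambda')\Big\}.
\]
Let $A''$ and $\Lambda''$ be the sums of $a(F)$ and $\ell(F)$ over the outer shrubs. Once the seeds are placed, Lemma~\ref{plans} gives the outer shrubs plans of load at most
\[
(1+\delta)\max\Big\{\frac{A''}{rD},\ p(A'',\Lambda'')\Big\}.
\]
By superadditivity again, all plans together have load at most
\begin{equation}\label{final}
(1+\delta)\max\Big\{\frac{a+s}{rD},\ p(a+s,\,d+1+s)\Big\}.
\end{equation}
Here $(a+s)/(rD)\le1-\eps/4$, and
\[
\frac1{p(a+s,\,d+1+s)}\ge\alpha\Big(1+\frac\eps4\Big)+(1-\alpha)(1-5\delta)\ge1+\frac{\alpha_0\eps}5 .
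\]
So \eqref{final} is at most $1-1/K$. By Claim~\ref{robust} and Lemma~\ref{whole}, $G$ almost contains $T$. This contradiction proves Theorem~\ref{main}.\qed

\section{On two related questions}\label{sec:q}
The first question is whether the factor $1+\eps$ can be removed for every $r$, as Conjecture~\ref{conj} predicts. Our embedding lemmas need loads bounded away from $1$, so graphs close to those of Section~\ref{sec:ext} would need a separate argument.

The second question concerns individual trees. In the range of Theorem~\ref{main}, with $a$ and $n/d$ large, the ratio $\phi(n,d,T)/n$ lies asymptotically between $a/(d+a)$ and $a/d$. Paths attain the upper end. The lower end is attained too.

\begin{prop}
Let $T$ be a double star with at most $d$ edges whose centres have degrees $a\le b$. Then $\phi(n,d,T)\le\frac{a-1}{d+a-1}\,n+1$.
\end{prop}

\begin{proof}
If a vertex of degree at least $d$ has a neighbour of degree at least $a$, then $T$ embeds greedily, starting with the smaller star. So in a graph without $T$, the set $L$ of vertices of degree at least $d$ is independent and satisfies $d|L|\le(a-1)(n-|L|)$.
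\end{proof}

We do not know which features of a tree determine its position between these two extremes.

\end{document}
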